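# The limit distribution of bivariate isotonic regression

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the pointwise rate and limit law of the isotonic least squares estimator with two covariates. The rate is $n^{-1/4}(\log n)^{-1/8}$, and the limit is a universal two-dimensional counterpart of Chernoff's distribution. The same law governs isotonic estimators of conditional distribution functions and quantiles. To construct it, we prove that the maximal action of curves in a Brownian potential has a renormalized continuum limit.

## 1. Introduction

### What was known

With one covariate, isotonic least squares and isotonic quantile estimators converge at rate $n^{-1/3}$ to Chernoff's distribution [Br, Wr]. Mösching and Dümbgen [MD] proved uniform rates for conditional distribution and quantile functions under stochastic order. This theory rests on a min–max formula over intervals.

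With two covariates, that formula involves arbitrary upper and lower sets, which do not form a Donsker class. The main known results are these.

* The estimator is consistent [HPW, RW]. Its distributional version is uniformly consistent, with no rate given [HZG].
* Its global mean squared error is at most $n^{-1/2}$ times a power of $\log n$ [CGS, HWCS].
* A different estimator, which uses only rectangles [FLN], has a limit law at rate $n^{-1/4}$ [HZ].

Deng, Han and Zhang [DHZ] note the lack of any limit theory for the least squares estimator itself. To my knowledge, even its exact pointwise rate was unknown.

### The limit law

Let $W$ be white noise on $\mathbb R^2$. For a path $\gamma:[s,t]\to\mathbb R$ and a function, measure or noise $g$, write
$$g[\gamma]=\int_s^t\!\int_0^{\gamma(t')}g(t',x)\,dx\,dt'.$$
For $L$ a power of two, an *$L$-polygon* is a continuous path that is linear between consecutive multiples of $1/L$. Let $\mu_L$ be the expected maximum of $W[\gamma]-\frac12\int\gamma'^2$ over $L$-polygons from $(0,0)$ to $(1,0)$. For $T$ a power of two, let $h_{T,L}$ maximize
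$$W[\gamma]-\tfrac12\int_{-T}^T(\gamma'^2+\gamma^2)$$
over $L$-polygons with $\gamma(\pm T)=0$.

**Theorem 1.**

(a) *The maximum of $W[\gamma]-\frac12\int\gamma'^2-\mu_L(t-s)$ over $L$-polygons from $(s,x)$ to $(t,y)$ converges in probability, locally uniformly on $\{s<t\}$, to a continuous random function. Moreover $\mu_L/\log L\to a_*\in(0,\infty)$.*

(b) *There is a random variable $H$ such that, for every $\delta>0$,*
$$\lim_{T\to\infty}\limsup_{L\to\infty}P(|h_{T,L}(0)-H|>\delta)=0.$$
*Its law is symmetric, has no atoms, has support $\mathbb R$, and has all moments.*

The constant $a_*$ is known from Otto, Palmieri and Wagner [OPW] and Otto and Palmieri [OP]. The latter prove $\mu_L=a_*\log L+O(1)$ and suggest that a renormalized limit should exist. Part (a) provides it.

### The statistical results

Let $(X_i,Y_i)$, $i\le n$, be i.i.d., and fix $\xi_0\in(0,1)^2$. The law of $(X,Y)$ may depend on $n$. The constants below and the law $P_0$ may not.

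**(A)** $X$ has a density $\pi$ on $[0,1]^2$ with $0<c\le\pi\le C$. Also $Y=f(X)+\varepsilon$, where $f$ is coordinatewise nondecreasing, $E(\varepsilon|X)=0$ and $E(e^{c|\varepsilon|}|X)\le C$.

**(B)** There are $\alpha,f_1,f_2,\pi_0>0$ and a law $P_0$ with variance $\sigma^2>0$ such that, for $\xi$ near $\xi_0$ and $d=|\xi-\xi_0|+n^{-1/4}$,
$$|f(\xi)-f(\xi_0)-(f_1,f_2)\cdot(\xi-\xi_0)|\le Cd^{1+\alpha},$$
$$|\pi(\xi)-\pi_0|+\mathcal W_1\big(\mathrm{Law}(\varepsilon|X=\xi),P_0\big)\le Cd^\alpha .$$
Here $\mathcal W_1$ is the Wasserstein distance.

**Theorem 2.** *Assume (A) and (B). Let $\hat f_n$ be any coordinatewise nondecreasing function minimizing $\sum_i(Y_i-\hat f_n(X_i))^2$. Then*
$$\frac{\hat f_n(\xi_0)-f(\xi_0)}{r_n}\Rightarrow H,\qquad r_n=\Big(\frac{\sigma^2f_1f_2}{\pi_0\,n}\Big)^{1/4}\Big(\frac{12}{a_*\log n}\Big)^{1/8}.$$

At such points, least squares therefore converges strictly faster than the rectangle estimator. This is consistent with the local minimax bound of [HZ], which takes a supremum over perturbations of $f$ not constrained by (B).

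Next, suppose $F_\xi(y)=P(Y\le y|X=\xi)$ is nonincreasing in $\xi$. Let $\hat F_\xi(y)$ be the antitonic regression of the indicators $1\{Y_i\le y\}$, as in [MD, HZG]. Extend it off the design to any stochastically ordered family of distribution functions.

**Corollary 3.** *Let $\pi$ be as above. Suppose $(\xi,y)\mapsto F_\xi(y)$ is $C^{1,\alpha}$ near $(\xi_0,y_0)$, where it has value $\beta\in(0,1)$ and $\xi$-derivatives $-f_1,-f_2<0$. Define $r_n$ with $\sigma^2=\beta(1-\beta)$. Then*
$$(\hat F_{\xi_0}(y_0)-\beta)/r_n\Rightarrow H.$$
*If also $F'_{\xi_0}(y_0)>0$, then every $\beta$-quantile $\hat Q$ of $\hat F_{\xi_0}$ satisfies $F'_{\xi_0}(y_0)(\hat Q-y_0)/r_n\Rightarrow H$.*

We do not treat three or more covariates, and we do not obtain a closed form for the law of $H$.

### Method

A level curve of $\hat f_n$ maximizes a sum of centered responses over a region bounded by a monotone curve. The gain from small-scale wiggles diverges logarithmically and acts as a stiffness at large scales. We prove tightness of the rescaled maximal energies (§3), list properties of their limits (§4), and show that these properties determine the limit (§5). We then add the regression function (§6–7).

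Several ideas have antecedents:

* bounding transversal fluctuations by curvature [J];
* shear invariance and coarse-graining for curves in a Brownian potential [DEHP, OPW, OP], and their link to matching [COP, COPW];
* the modification argument of [BK], and uniqueness of subsequential limits through axioms [GM];
* the entropy bound on selection bias [RZ];
* the averaging argument of [AW] for uniqueness of ground states.

Constants $c,C>0$ may change from line to line.

## 2. Two discrete models

We use the up-right matching theorem [Sh, LS]. For $N\ge2$ independent uniform points in a square, with independent random signs,
$$E\max_{U\text{ upper set}}\ \sum_{U}\text{signs}\ \asymp\ \sqrt N\log^{3/4}N.\tag{1}$$

**Lemma 4.** *Consider a marked Poisson process or i.i.d. sample whose intensity in a rectangle is at most $N/\text{area}$. Suppose the marks satisfy $P(|\zeta|>u\mid\text{position})\le q(u)\le1$. Then*
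$$E\sup_U\Big|\sum_U\zeta-E\sum_U\zeta\Big|\le C\sqrt N\log^{3/4}(N+2)\int_0^\infty\!\sqrt{q(u)}\,du,$$
*where $U$ runs over upper subsets of the rectangle. In a square, the same bound holds for the signed regions between a horizontal axis and $1$-Lipschitz paths over subintervals.*

*Proof.* Symmetrize. Adding independently signed points increases the expected supremum, so we may Poissonize at the cost of a constant. Write $|\zeta|=\int1\{|\zeta|>u\}\,du$. For each $u$, add points until the retained points have constant intensity and mean number $CNq(u)$, and apply (1).

After a rotation, regions above $1$-Lipschitz graphs are upper sets. Extending a path by constants adds two rectangles, which are signed sums of quadrants. ∎

If the marks have uniformly exponential tails and conditional absolute mean at most $\eta$, we may take $q(u)=\min(1,\eta/u,Ce^{-cu})$. Then
$$\int\sqrt q\le C\eta^{1/4}.\tag{2}$$

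Fix a mark law with mean zero, variance one and an exponential moment. For a marked Poisson process $(z_i,\varepsilon_i)$ of unit intensity, let $\tau G(\tau)$ be the expected maximum of $(\sum\varepsilon_i\delta_{z_i})[\gamma]$ over $1$-Lipschitz paths from $(0,0)$ to $(\tau,0)$. Then
$$G(\tau)\le C\log^{3/4}(\tau+2),\qquad G(\tau)\ge c\log^{3/4}\tau\quad(\tau\ge2).\tag{3}$$
The upper bound is Lemma 4. For the lower bound, subtract an independent copy of the process. By reflection, this at most doubles the expectation. Then apply Jensen's inequality to the moduli of the marks, and use (1).

The function $\tau G(\tau)$ is nonnegative and superadditive. By thinning and Jensen's inequality, $G(\tau)/\tau$ is nonincreasing. Hence $\tau G(\tau)$ is locally Lipschitz, with derivative in $[0,2G(\tau)]$.

Let $L$ be large and put $\Lambda=\log L$. We treat two models together.

**Poisson model.** Put $\theta=G(L)^{-2/3}\asymp\Lambda^{-1/2}$ and $\lambda=\theta L^2$. Let $M=\lambda^{-1/2}\sum\varepsilon_i\delta_{z_i}$, where the process now has intensity $\lambda$. Paths are $\theta^{-1}$-Lipschitz and have energy
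$$A_L(\gamma)=M[\gamma]-\theta^{-2}(t-s).$$

**Polygon model.** Put $\theta=0$ and $M=W$. All times are multiples of $1/L$. Paths are $L$-polygons and have energy
$$A_L(\gamma)=W[\gamma]-\tfrac12\int\gamma'^2-\mu_L(t-s).$$

Write $p\preceq q$ if a path joins $p$ to $q$. Let $A_L(p,q)$ be the maximal energy, and call maximizers *geodesics*. For $p\preceq z\preceq q$,
$$J(p,z,q):=A_L(p,q)-A_L(p,z)-A_L(z,q)\ge0,$$
with equality if $z$ lies on a geodesic. Let $j=EJ$, a deterministic function of three points.

For $q-p=(\Delta t,\Delta x)$, put
$$\tau(p,q)=\sqrt{\Delta t^2-\theta^2\Delta x^2},\qquad \kappa(p,q)=\frac{\Delta x^2}{\Delta t+\tau}.$$
In both models,
$$EA_L(p,q)=\psi(\tau)-\kappa,$$
where $\psi=\psi_L$ is superadditive and $\psi(1)=0$. For polygons this follows from invariance under translations and shears $(t,x)\mapsto(t,x+vt)$. For the Poisson model it follows from invariance under translations and the maps
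$$(t,x)\mapsto(1-\theta^2v^2)^{-1/2}(t+\theta^2vx,\ x+vt),\tag{4}$$
which preserve area and the class of paths. There $\psi(\tau)=\theta^{-2}\tau\{G(L\tau)/G(L)-1\}$. In both models, for fixed $\Delta t$, the mean is largest at $\Delta x=0$.

As a function of slope, $\kappa/\Delta t$ has second derivative at least one. So if $z$ is at vertical distance $y$ from the chord $pq$,
$$\mathfrak d:=\kappa(p,z)+\kappa(z,q)-\kappa(p,q)\ge2y^2/\Delta t .$$
Put $\tau_1=\tau(p,z)$ and $\tau_2=\tau(z,q)$, so that $\tau(p,q)=\tau_1+\tau_2+\theta^2\mathfrak d$. Define
$$e(a,b)=\psi(a+b)-\psi(a)-\psi(b)\ge0,\qquad \varphi(d)=d+\psi(\theta^2d).$$
Then
$$j(p,z,q)=\varphi(\mathfrak d)+e(\tau_1,\tau_2)+e(\tau_1+\tau_2,\theta^2\mathfrak d).\tag{5}$$
By (3), $\varphi(d)\ge cd$ for $d\ge L^{-1/2}$, and $\varphi(d)\le Cd$ for $d\le L$. In the Poisson model, for durations at most $L$, the Lipschitz bound on $\tau G(\tau)$ also gives
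$$j(p,z,q)\le C\theta^{-2}\{\tau(p,q)-\tau(p,z)\}.\tag{6}$$

**Concentration.** Consider a supremum of $\pm M[\gamma]$ plus deterministic terms, over paths in a box of area $v$ around the axis. With probability at least $1-e^{-u}$, it lies within $C\sqrt{uv}$ of its mean. For polygons this holds for all $u\ge1$, by Gaussian concentration. For the Poisson model it holds for $1\le u\le\lambda v$, by Herbst's argument and Wu's inequality [Wu]:
$$\mathrm{Ent}(e^F)\le E\Big[e^F\!\int(DF\,e^{DF}-e^{DF}+1)\,d\nu\Big].$$
Here $\nu$ is the marked intensity and $DF$ is the effect of adding one point. For our suprema, that effect is at most $|\varepsilon|/\sqrt\lambda$ in absolute value.

## 3. Uniform estimates

Let $\bar A=A_L-EA_L$, and put
$$S(\ell,w)=\sup\{|\bar A(p,q)|:\ p\preceq q\text{ in }[0,\ell]\times[-w,w]\}.$$
Scales $\ell$ are integer powers of two. Call $(\rho,u)$ *admissible* if $\rho\ge1$ and $1\le u\le\rho\sqrt L$.

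**Lemma 5.** *For $L^{-1/4}\le\ell\le L^{1/4}$ and admissible $(\rho,u)$,*
$$P\big(S(\ell,\rho\ell)>\Lambda^2\ell\rho^{3/5}u^{3/4}\big)\le e^{-u}.$$

*Proof.* In the Poisson model, all paths stay in $|x|\le2\rho\ell/\theta$. Rescale this box to a square. Lemma 4 gives
$$E\sup|M[\gamma]|\le C\ell\sqrt{\rho/\theta}\,\log^{3/4}(L\rho),$$
and concentration finishes this case.

For polygons, take a union bound over fine nets and dyadic heights, using Dudley's bound between net points. With probability $1-e^{-u}$, every triangle or trapezoid $V$ with vertices at lattice times in $[0,\ell]$ and absolute heights at most $w$ satisfies
$$|W(V)|\le C\sqrt{(|V|+L^{-6})u_w},\qquad u_w=u+\log(L+w).$$
Build a polygon of maximal absolute height $w$ from its chord by $O(\Lambda)$ generations of bisection. A triangle of duration $b$ and displacement $y$ adds at least $2y^2/b$ to $\frac12\int\gamma'^2$. Spend half of this cost in the inequality $C\sqrt{byu_w}-y^2/b\le Cb\,u_w^{2/3}$. We obtain
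$$W[\gamma]-\tfrac12\int\gamma'^2+\kappa(p,q)\le C\ell\big(\Lambda u_w^{2/3}+\sqrt{\rho u_w}\big)-(w-\rho\ell)_+^2/\ell .$$
Maximize over $w$, use the chord for a lower bound, and integrate in $u$ to bound the mean. ∎

This proof also gives $\mu_L\le\Lambda^2$. With (3) and superadditivity, it follows that $|\psi(b)|\le C\Lambda^2b$ for $b\le1$ in both models. The variables below have moments that are at most polynomial in $L$, so events of probability $e^{-\sqrt L}$ are negligible when we integrate tails.

**Proposition 6.** *For $L^{-1/8}\le\ell\le L^{1/8}$ and admissible $(\rho,u)$,*
$$P\big(S(\ell,\rho\ell)>K\ell\rho^{2/3}u^{5/6}\big)\le e^{-u},\tag{7}$$
*with $K$ independent of $L$.*

*Proof.* By Lemma 5, (7) holds for $\ell\in[L^{-1/4},L^{1/4}]$ with $K=\Lambda^2$. It holds there with $K=1$ if $\rho u\ge\Lambda^{30}$.

Suppose (7) holds on a subrange $[1/\Omega,\Omega]$ with some $2\le K\le\Lambda^2$. We show that it holds with constant $C\sqrt K$ on $[\Lambda^C/\Omega,\Omega/\Lambda^C]$. Iterating $\lceil\log\Lambda\rceil$ times then proves the proposition.

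Divide times, heights and energies by $\ell$, so that $\ell=1$. We may assume $\rho\le\Lambda^{30}$. All endpoints will lie in $\mathcal R=[-1,3]\times[-4\rho,4\rho]$.

*Step 1: confinement.* Let $1\le u\le\sqrt L$ and $w=C(\rho+K^{3/4}u^{5/8})$. With probability $1-e^{-u}$, for every $k\ge0$ and all pairs in $[-1,3]\times[-2^kw,2^kw]$,
$$|\bar A|\le CK(2^kw)^{2/3}(u+k)^{5/6}.$$
Suppose a geodesic has maximal absolute height in $(2^{k-1}w,2^kw]$, $k\ge1$, attained at $z$. Since $J(p,z,q)=0$, the value $j(p,z,q)$ is at most three times the displayed bound. But (5) gives $j(p,z,q)\ge c4^kw^2$, a contradiction. So on this event all geodesics stay in $|x|\le w$.

Apply this at any scale $\ell'$ in the assumed range to the geodesic from $(0,0)$ to $(a+b,0)$, cut at time $a$. The mean energies of its two pieces, evaluated at their endpoints, are at most $\psi(a)$ and $\psi(b)$. Therefore
$$e(a,b)\le CK^2\ell'\qquad(a+b\le\ell').\tag{8}$$

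*Step 2: fixed endpoints.* With probability $1-e^{-u}$, $A_L(p,q)$ equals the maximum restricted to $|x|\le w$. By concentration, it lies in a deterministic interval of length $C\sqrt{uw}$ with probability $1-2e^{-u}$. For $u\ge2$, these intervals contain the median. Integrating the tails to pass from median to mean gives
$$P\big(|\bar A(p,q)|>CK^{3/8}\rho^{1/2}u^{13/16}\big)\le e^{-u}.\tag{9}$$

*Step 3: moving an endpoint.* Let $\delta\in[\Lambda^{-C},1/4]$ be a power of two. A *small move* is a triple $p\preceq q\preceq q'$ in $\mathcal R$ such that $pq$ has duration at least $\delta$ and $q'-q=(b,y)$ with $|y|\le b\le\delta^6$. We claim that
$$j(p,q,q')\le CK^2\rho^2\delta^{1/4}.\tag{10}$$

Put $u_0=C\log(1/\delta)$ and $w=CK\rho u_0$. If $\theta w>\delta/8$, then (6) gives $j\le C\theta^{-2}\sqrt b\le Cw^2\delta$, which suffices.

Suppose $\theta w\le\delta/8$. By Step 1 and (7), with probability $1-\delta$ both of the following hold:

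* all geodesics stay in $|x|\le w$;
* $|\bar A|\le CK\delta^{1/3}w^{2/3}u_0^{5/6}$ for all pairs in that strip of duration at most $3\delta$.

Let $z$ be the point of a geodesic from $p$ to $q'$ at time $\delta$ before $q$. Then $z\preceq q$, and superadditivity gives $J(p,q,q')\le J(z,q,q')$. The triple $(z,q,q')$ has $\mathfrak d\le Cw^2b/\delta^2$. By (5) and (8), $j(z,q,q')\le Cw^2\delta^4+CK^2\delta$. Thus, with probability $1-\delta$,
$$J(p,q,q')\le CK^2\rho^2\delta^{1/4}\quad\text{for all small moves.}\tag{11}$$
By (9), $\|J-j\|_{L^2}\le CK\rho$. The exceptional event therefore contributes at most $\delta j+CK\rho\sqrt\delta$ to $j$, and (10) follows. Time reversal gives the same statements for left endpoints.

*Step 4: a grid.* Let $\rho u\le\Lambda^{30}$. Put $N=K\rho u$ and take $\delta\asymp N^{-8}$. For small moves, (10) gives
$$\bar A(p,q')-\bar A(p,q)-\bar A(q,q')=J-j\ge-C.\tag{12}$$
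Take a grid of mesh $\delta^6/8$, and a pair in $[0,1]\times[-\rho,\rho]$ of duration at least $3\delta$. Move its endpoints outward to the grid for an upper bound on $\bar A$, and inward for a lower bound. By (12),
$$|\bar A(p,q)|\le\max_{\text{grid pairs}}|\bar A|+2\sup_{\text{duration}\le3\delta}|\bar A|+C.$$

There is one exception: in the Poisson model, inward moves may destroy the relation $\preceq$. In that case $\tau(p,q)\le C\delta^3$ and $\theta^{-1}\le C\rho/\delta$, so $\bar A(p,q)\ge M[\text{chord}]-C$. Trapezoids form a VC class. Hence the supremum of $|M[\text{chord}]|$ is at most $C\sqrt{\rho u}$ with probability $1-e^{-u}/2$.

Apply (9) to the grid pairs and (7) to time intervals of length $4\delta$, both with $u'=u+C\log N$. With probability $1-e^{-u}$,
$$S(1,\rho)\le CK^{3/8}\rho^{1/2}u'^{13/16}+CK\delta^{1/3}\rho^{2/3}u'^{5/6}\le C\sqrt K\rho^{2/3}u^{5/6}.\qquad∎$$

Put $B_L=A_L+\kappa=\bar A+\psi(\tau)$. Extend it by zero to unrelated pairs, and by rounding times in the polygon model. Define
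$$B_L^\ell(p,q)=\frac{B_L(\ell p,\ell q)-\tau(p,q)\psi(\ell)}{\ell},\qquad\|B\|=\sup_{0\le s\le t\le1;\ x,y}\frac{|B(s,x;t,y)|}{1+|x|+|y|}.$$

**Corollary 7.** *For each fixed $\ell$, the fields $B_L^\ell$ are asymptotically tight for locally uniform convergence. Their limits are continuous and vanish at $s=t$. The asymptotic bounds on their moduli of continuity do not depend on $\ell$. For large $L$ and $1\le u\le\sqrt L/2$,*
$$P(\|B_L^\ell\|>Cu^{5/6})\le e^{-u}.$$

*Proof.* For fixed $\rho,\delta$ and large $L$, (11) applies. Together with (10) and the identity in (12), it bounds the oscillation of $\bar A$ on pairs of duration at least $\delta$: two nearby endpoints can be moved to a common point. Shorter pairs are controlled by (7).

For the mean, rescale so that $\ell=1$ and $\psi(1)=0$. By (8), $|\psi(2^{-k})|\le Ck2^{-k}$. Use the binary expansion of $b\le1$, with the crude bound on $\psi$ below the range of Proposition 6. This gives $|\psi(b)|\le Cb\log(2/b)+o(1)$. Also $\psi(a+b)-\psi(a)=\psi(b)+e(a,b)$. So (8), and (10) for points on the axis, give asymptotic equicontinuity of $\psi$.

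Longer time intervals are covered by larger scales. The tail bound follows from (7) by a union bound over dyadic $\rho$. ∎

## 4. Subsequential limits

Let $B$ be continuous on $\{s\le t\}$, zero at $s=t$, and of finite norm on every unit time interval. For $s<t$, put $A=B-(y-x)^2/(2(t-s))$. Suppose that for every intermediate time $t$,
$$A(p,q)=\max_x\{A(p;t,x)+A(t,x;q)\}.\tag{13}$$
Define the energy $A(\gamma)$ of a continuous path as the infimum, over partitions, of the sum of $A$ between consecutive points. It is upper semicontinuous and additive under concatenation. We need three deterministic facts.

**(P1)** *Suppose the norms of $B$, the duration, the absolute end heights and $-A(\gamma)$ are all at most $R$. Then $\gamma$ is $\frac12$-Hölder, with a constant depending only on $R$. The same holds in the discrete models.*

To see this, cut $\gamma$ at integer times and at a time of maximal absolute height $w$. This gives $-R\le C_R(1+w)-(w-R)_+^2/(2R)$, which bounds $w$. Cutting at two arbitrary times then bounds $\Delta x^2/\Delta t$.

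**(P2)** *Geodesics exist. If $g$ is bounded with compact support, or $g(t,x)=v-x$, then*
$$A^g(p,q)=\max_\gamma\{A(\gamma)+g[\gamma]\}$$
*is attained. For compactly supported $g$, the path energy associated with $A^g$ is $A(\gamma)+g[\gamma]$.*

Geodesics are obtained by repeated bisection in (13), using the bound in (P1). Maximizers exist by compactness and semicontinuity. The last assertion holds because maximizers over short intervals are uniformly close to their chords, by the quadratic cost.

**(P3)** *Suppose $B_L\to B$ locally uniformly, with bounded norms on each unit interval. Then $A_L^g\to A^g$ for dyadic times and converging end heights. Paths with bounded endpoints that are within $o(1)$ of optimal are relatively compact, and their limits are optimal.*

If $\gamma_L\to\gamma$, then testing on fixed partitions gives $\limsup A_L(\gamma_L)\le A(\gamma)$. Conversely, given $\gamma$ of finite energy, join the points of a fine dyadic partition by $A_L$-geodesics. By (P1) the resulting path is close to $\gamma$, and its limiting energy is at least $A(\gamma)$. Compactness follows from (P1).

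**Definition.** A *landscape* is a white noise $W$ together with a random $B$ as above, such that:

* **(L1)** Equation (13) holds, and $EB(0,0;1,0)=0$.
* **(L2)** The restrictions of $(W,B)$ to disjoint time intervals are independent.
* **(L3)** The joint law of $W$ and $B(p,q)-W[\text{chord }pq]$ is invariant under translations and shears.
* **(L4)** The fields $B^\ell(p,q)=\ell^{-1}\{B(\ell p,\ell q)-(t-s)EB(0,0;\ell,0)\}$, $\ell\in2^{\mathbb Z}$, are tight. For some $c>0$, $\sup_\ell E\exp(c\|B^\ell\|^{6/5})<\infty$.
* **(L5)** For bounded $g$ of compact support, $(W+g,A^g)$ has the law of $(W,A)$ weighted by $\exp(W(g)-\frac12\|g\|_2^2)$.

The transformations in (L3) and (L4) change path energies only by scaling and by terms depending on the endpoints. So they map geodesics to geodesics.

**Proposition 8.** *In either model, every subsequential limit of $(M,B_L)$ is a landscape.*

*Proof.* The noise converges in finite-dimensional distributions by the central limit theorem. By Corollary 7 and almost sure representation [VW, Theorem 1.10.4], we may assume the hypotheses of (P3) along a further subsequence.

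Property (L1) follows from (P1) and uniform integrability. Property (L2) is inherited, and (L4) is Corollary 7. Property (L3) is inherited too, because the maps (4) converge to shears.

For polygons, (L5) follows from the Cameron–Martin formula and (P3). In the Poisson model, tilt the mark law at $z$ by the normalized density $\exp(g(z)\varepsilon/\sqrt\lambda)$. The log likelihood ratio is $M(g)-\frac12\|g\|_2^2+o_P(1)$. By Le Cam's third lemma, the tilted model converges to the weighted law.

On the other hand, tilted marks have mean $g/\sqrt\lambda+O(1/\lambda)$. They can be coupled to the original marks with absolute mean difference $O(\lambda^{-1/2})$. By Lemma 4 and (2), the tilted noise is $M[\gamma]+g[\gamma]+o_P(1)$, uniformly over paths with bounded endpoints. By (P3), the tilted model also converges to $(W+g,A^g)$. ∎

## 5. Uniqueness

**Theorem 9.** *All landscapes have the same law, and in a landscape $B$ is a function of $W$.*

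*Proof.* Couple two landscapes $(W,A)$ and $(W,A')$ so that they are conditionally independent given $W$. The triple satisfies (L2), (L3) and (L5). Indeed, these properties say that each conditional law given $W$ factorizes over time intervals and is equivariant under the stated transformations. Both features pass to the product of the conditional laws.

It suffices to show that $D=A-A'$ vanishes. Put $d(\ell)=\ell^{-1}ED(0,0;\ell,0)$.

Fix $p_0=(0,x)$ and $q_0=(1,y)$, and choose measurably an $A$-geodesic $\gamma$ between them. At level $k$, put $\ell=2^{-k}$ and $N_i=\lfloor\gamma(i\ell)/\ell\rfloor$.

A *cell* is a triple of integers $(i,a,b)$. Its *local picture* is obtained by mapping $(i\ell,a\ell)$ and $((i+1)\ell,b\ell)$ to $(0,0)$ and $(1,0)$, as in (L3) and (L4). The local picture depends only on the time slab $[i\ell,(i+1)\ell]$, and has the law of $(W,B^\ell,B'^\ell)$ on $[0,1]$.

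We say that $\gamma$ *visits* the cells $(i,N_i,N_{i+1})$. In their local pictures, $\gamma$ is a geodesic with end heights in $[0,1)$.

*Step 1: selection by the geodesic costs bounded entropy per slab.* Let $\mathcal H_k$ be the Shannon entropy of $N=(N_i)$, and let $\mathsf p$ be its probability mass function. Let $V\ge0$ be a function of a local picture, and $V_i$ its value at the $i$th visited cell. Summing over all possible label sequences and using (L2),
$$E\big[\mathsf p(N)e^{\sum_iV_i}\big]\le(Ee^V)^{2^k}.$$
Jensen's inequality gives $E\sum_iV_i\le\mathcal H_k+2^k\log Ee^V$.

Take $V=\|B^{\rm loc}\|$. By the quadratic cost, the next-level label at the midpoint of slab $i$ is within $C(1+V_i)$ of $N_i+N_{i+1}$. At each old time there are two possible new labels. An integer variable with absolute mean $m$ has entropy at most $C+\log(1+m)$. By concavity,
$$\mathcal H_{k+1}\le\mathcal H_k+2^k\{C+\log(1+2^{-k}\mathcal H_k)\}.$$
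Hence $\mathcal H_k\le C2^k$. So for every $V\ge0$ and every $b>0$,
$$2^{-k}E\sum_iV_i\le\frac{C+\log Ee^{bV}}{b}.\tag{14}$$
The same holds along an $A'$-geodesic.

*Step 2: a submartingale.* Define $X_k$ on slab $i$ as $\ell^{-1}D$ evaluated at the two endpoints of $\gamma$ in that slab. If $z$ lies on an $A$-geodesic from $p$ to $q$, then
$$D(p,q)\le D(p,z)+D(z,q).$$
The reverse inequality holds on an $A'$-geodesic. Apply (14) along both geodesics, with
$$V_\ell=\sup_{x',y'\in[0,1]}|(B^\ell-B'^\ell)(0,x';1,y')|.$$
We obtain
$$E|D(p_0,q_0)-d(\ell)|+E\int_0^1|X_k-d(\ell)|\le\frac{3(C+\log Ee^{bV_\ell})}{b}.\tag{15}$$
With $b=1$, this shows that $d(2^{-k})$ and $E\int|X_k|$ are bounded.

Thus $(X_k)$ is an $L^1$-bounded submartingale on the product of the probability space and $[0,1]$. The filtration reveals the whole environment and the first $k$ binary digits of time. So $X_k$ converges almost everywhere, and $X_{k+m}-X_k\to0$ in measure. For fixed $m$ and $c>0$, it follows that
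$$2^{-k}\sum_iP(X_{k+m}\text{ oscillates by more than }c\text{ on slab }i)\to0.\tag{16}$$

*Step 3: a dichotomy.* Let $Z_\ell=(B^\ell-B'^\ell)(0,0;1,0)$, which has mean zero.

Suppose $E|Z_\ell|\to0$ along some sequence $\ell\to0$. By (L3) and tightness, $V_\ell\to0$ in probability. By (L4), $Ee^{bV_\ell}\to1$ for every $b$. Then (15) gives $D(p_0,q_0)=\lim d(\ell)$, and this limit is zero by (L1). The same argument applies on every dyadic interval. By (13) and continuity, $D=0$.

Otherwise, since $Z_\ell$ is bounded in $L^2$, there is $c>0$ such that
$$P(Z_\ell>c)\ge c,\qquad P(Z_\ell<-c)\ge c\qquad\text{for all small }\ell.\tag{17}$$
We show that (17) contradicts (16), by forcing the geodesic through places where $D$ oscillates.

*Step 4: good cells.* Choose constants $m$, $\eta<1/8$, $R$, $K$, $R'$, in this order and independently of $k$. Let $0\le\chi\le1$ be smooth, equal to one on $[-\eta/4,\eta/4]$ and zero outside $[-\eta/2,\eta/2]$. For disjoint closed dyadic intervals $I_+,I_-\subset(3/8,5/8)$ of length $2^{-m}$, put
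$$\mathcal T=[\tfrac14,\tfrac34]\setminus\operatorname{int}(I_+\cup I_-),\qquad g(t,x)=K1_{\mathcal T}(t)\chi'(x).$$
Up to a constant, $g[\gamma]$ is the reward $K\int_{\mathcal T}\chi(\gamma)$.

Call a cell *good* if its local picture has these three properties.

1. For some such $I_\pm$, the value of $2^mD^{\rm loc}$ across $I_+$ exceeds its value across $I_-$ by more than $c$, whenever the four end heights lie in $[-\eta,\eta]$.
2. $\|B^{\rm loc}\|\le R$.
3. $|W^{\rm loc}(g)|\le R'$ for each of the finitely many choices of $I_\pm$.

Each failure probability can be made arbitrarily small, uniformly for large $k$. For the first property, choose $m$ using (17) and (L2), and then $\eta$ using tightness. Applying (14) to the indicator of failure, we can arrange that
$$2^{-k}\sum_iP(\text{the visited cell in slab }i\text{ is good})\ge\tfrac12.\tag{18}$$

*Step 5: forcing.* Suppose $\gamma$ visits a good cell, and take the corresponding $I_\pm$ and $g$. Transport $g$ to the original coordinates and divide it by $\ell$. This preserves its $L^2$ norm. Below, times, heights and energies are in the local units of the cell.

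Reroute $\gamma$ inside the slab by concatenating geodesics through finely spaced points of $[\frac14,\frac34]\times\{0\}$. By (P1), we can keep the new path within $\eta/4$ of that segment. The loss of $A$-energy is at most some $R_1=R_1(R,\eta)$, and the new path collects the full reward.

Let $\tilde\gamma$ be any $A^g$-geodesic from $p_0$ to $q_0$. Comparing it with the rerouted path shows that
$$\{A(p_0,q_0)-A(\tilde\gamma)\}+K\int_{\mathcal T}(1-\chi(\tilde\gamma))\le R_1.$$
Both terms are nonnegative. Hence every subpath of $\tilde\gamma$ is within $R_1$ of $A$-optimal. Also, $|\tilde\gamma|\le\eta/2$ on $\mathcal T$ outside a set of measure $R_1/K$.

For large $K$, there are times in $[\frac14,\frac5{16}]$ and in $[\frac{11}{16},\frac34]$ at which $|\tilde\gamma|\le\eta/2$. Between them, (P1) gives a Hölder constant independent of $K$. The components of $\mathcal T$ have length at least $2^{-m}$. So for $K$ large enough,
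$$|\tilde\gamma|\le\eta\quad\text{on }\mathcal T\cap[\tfrac38,\tfrac58].$$
Since $g$ vanishes during $I_\pm$, the shift does not change $D$ across these intervals.

Let $F_{i,a,b}$ be the event that the chosen geodesic is within $\eta$ of the cell's chord at local times $3/8$ and $5/8$, and that $X_{k+m}$ oscillates by more than $c$ on slab $i$. We have shown that the shifted triple $(W+g,A^g,A'^g)$ lies in $F_{i,a,b}$. The third property of good cells bounds the density in (L5). Summing over the choices of $I_\pm$,
$$P(\text{cell }(i,a,b)\text{ is visited and good})\le C\,P(F_{i,a,b}),$$
with $C$ independent of the cell and of $k$.

For fixed $i$, the events $F_{i,a,b}$ are disjoint. Indeed, two chords within $2\eta$ of each other at times $3/8$ and $5/8$ are within $8\eta<1$ at times $0$ and $1$. Summing over $a,b$ and averaging over $i$, we find that (18) contradicts (16). ∎

Both models therefore converge to the same landscape. Since $B$ is a function of $W$, the polygon model converges in probability. The axioms are preserved by dyadic scaling and by the reflection $x\mapsto-x$, so the landscape has these symmetries.

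Define $a_*$ by $EB(0,0;2,0)=2a_*\log2$. This is the mean of $J((0,0),(1,0),(2,0))\ge0$. If it were zero, scaling and translation would make the axis almost surely a geodesic. By (L5), the same would hold for $A^g$. This is impossible when $g$ gives a large reward away from the axis. So $a_*>0$.

Now $\psi_L(2)\to2a_*\log2$ in both models. For polygons, $\psi_L(2)=2(\mu_{2L}-\mu_L)$, which completes the proof of Theorem 1(a). For the Poisson model, $\psi_L(2)=2G(L)^{1/3}\{G(2L)-G(L)\}$. Hence $G(2L)^{4/3}-G(L)^{4/3}\to\frac43a_*\log2$, and
$$\theta^{-2}=G(L)^{4/3}\sim\tfrac43a_*\log L.\tag{19}$$
This is the same constant as the one found for min–max matching in [COPW].

## 6. The ground state

For $v\in\mathbb R$, let
$$\mathcal E_v(\gamma)=A(\gamma)+\int(v\gamma-\gamma^2/2).$$
A *ground state at level $v$* is a path on $\mathbb R$ with $\gamma(t)=o(|t|)$ that maximizes $\mathcal E_v$ between its endpoints on every compact interval. Constants may now depend on $v$.

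Let $R_i$ be one plus the norm of $B$ on $[i,i+1]$, and put
$$R_*=\sup_{k\ge1}k^{-1}\sum_{-k\le i<k}R_i^2.$$
By the maximal ergodic inequality, $R_*$ has all moments. The next two estimates and Lemma 10 hold both in the landscape and in the Poisson model, where $R_*$ is tight.

First, every path on $[i,i+1]$ satisfies
$$\mathcal E_v(\gamma)\le CR_i^2-\tfrac18\sup\gamma^2.\tag{20}$$
To see this, cut at times where $|\gamma|$ takes its maximum $w$ and its minimum $w'$. The energy is at most $3R_i(1+2w)+|v|w-\frac12(w-w')^2-\frac12w'^2$.

Second, if $s,t$ are integers with $t-s\ge|x|+|y|+2$, then some path from $(s,x)$ to $(t,y)$ satisfies
$$\mathcal E_v(\gamma)\ge-C\Big(|x|^3+|y|^3+\sum_{s\le i<t}R_i^2\Big).\tag{21}$$
Move to height zero and then to $y$, using unit-time $A$-geodesics whose end heights differ by at most one. Such a piece starting at $(i,x')$ has absolute height at most $C(R_i+|x'|)$. Its energy is therefore at least $-C(R_i^2+x'^2)$.

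**Lemma 10.** *Let $T$ be a power of two and $|\gamma(\pm T)|\le cT$, with $c$ small. Suppose $\gamma$ is within one of $\mathcal E_v$-optimal on all subintervals of $[-T,T]$. Put $Z(k)=\sum_{-k\le i<k}\sup_{[i,i+1]}\gamma^2$. Then*
$$Z(k)\le C(R_*k+R_*^{3/2})+o(1)$$
*as $T\to\infty$ with $k$ and $R_*$ bounded.*

*Proof.* Comparing (20) with (21) gives
$$Z(i)\le C(|\gamma(i)|^3+|\gamma(-i)|^3+R_*i)\qquad\text{if }|\gamma(\pm i)|\le i/2,\ i\ge2.$$
In particular, $Z(T)/T^3$ is small. Suppose $Z(2k)\le\epsilon k^3$ for a small fixed $\epsilon$. Some $i\in[k,2k]$ has $\gamma(i)^2+\gamma(-i)^2\le Z(2k)/k$. Therefore
$$Z(k)\le C(Z(2k)/k)^{3/2}+CR_*k\le Z(2k)/32+CR_*k.$$
The smallness condition passes to the next scale as long as $k^2\ge CR_*$. For such dyadic $k$, iteration gives $Z(k)\le CR_*k+(k/T)^5Z(T)$. Monotonicity of $Z$ handles the remaining $k$. ∎

Consider such paths with $T\to\infty$ and suboptimality tending to zero, either in the landscape or along converging Poisson models. By Lemma 10, (P1) and (P3), they are relatively compact, and **every limit is a ground state**. In particular, ground states exist, and each satisfies $|\gamma(0)|\le CR_*^{3/4}$.

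**Proposition 11.** *For each $v$, the ground state $h_v$ is almost surely unique. It is stationary and has the law of $h_0+v$.*

*Proof.* Let $h_v^+(t)$ and $h_v^-(t)$ be the supremum and infimum of $\gamma(t)$ over ground states. These processes are stationary and have all moments. By (L3), $h_v^\pm$ has the law of $h_0^\pm+v$.

We use a comparison principle. If $\gamma,\gamma'$ are maximizers at levels $v<v'$, and $\gamma\le\gamma'$ at both ends, then $\gamma\le\gamma'$ throughout. Otherwise, adding their optimality inequalities on an excursion where $\gamma>\gamma'$ would give $(v'-v)\int(\gamma-\gamma')\le0$.

Fix $v>0$. On $[-k,k]$, let $\Gamma$ maximize $\mathcal E_v$ with end heights $k^{1/6}$. Let $\Gamma'$ maximize $\mathcal E_{2v}$ with end heights $-k^{1/6}$. By comparison, with probability tending to one, $h_0^+\le\Gamma$ and $\Gamma'\le h_{3v}^-$.

By (20) and (21), both paths have $Z(k)=O_P(k)$. Choose an integer $i\in[k-2\sqrt k,k-\sqrt k]$ such that both have height $O_P(k^{1/4})$ at $\pm i$. Using (20) and (21) outside $[-i,i]$, either path can be given the other's end heights at cost $O_P(k^{3/4})$. Thus
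$$\mathcal E_v(\Gamma)\ge\mathcal E_v(\Gamma')-O_P(k^{3/4}),\qquad\mathcal E_{2v}(\Gamma')\ge\mathcal E_{2v}(\Gamma)-O_P(k^{3/4}).$$
Adding gives $v\int(\Gamma-\Gamma')\le O_P(k^{3/4})$. So the average of $h_0^+-h_{3v}^-$ over $[-k,k]$ is at most $o_P(1)$. Stationarity and uniform integrability give $Eh_0^+(0)\le Eh_0^-(0)+3v$. Let $v\downarrow0$, and use continuity of paths. ∎

**Proof of Theorem 1(b).** Put $H=h_0(0)$. The convergence follows from (P3), Lemma 10 and Proposition 11. The moments are finite by Lemma 10, and reflection gives symmetry.

*Full support.* Suppose $P(H\in I)=0$ for an open interval $I$. By stationarity and continuity, $h_0$ almost surely avoids $I$. By (L5), so does the ground state of $A^g$. Let $g$ give the reward $K\int_0^1\chi(\gamma)$, where $\chi\ge0$ is a nonzero bump supported in $I$. The ground state of $A^g$ collects no reward, so it is also a ground state of $A$, and equals $h_0$. For large $K$, a fixed detour through the bump beats $h_0$. This is a contradiction.

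*No atoms.* Fix $x$, and let $\mathcal Z=\{t\in[0,1]:h_0(t)=x\}$. Let $J_\ell(t)$ be $J$ evaluated at height $x$ and times $t,t+\ell,t+2\ell$. The law of $J_\ell(t)/\ell$ does not depend on $t$ or on dyadic $\ell$, and it has positive mean. Choose $\epsilon>0$ with $P(J_\ell(t)>\epsilon\ell)=p>0$.

By (L2), the integral of $1\{J_\ell>\epsilon\ell\}$ over any subinterval of $[0,1]$ has variance $O(\ell)$. Hence these indicators almost surely converge weakly in $L^2[0,1]$ to the constant $p$.

If $t,t+\ell,t+2\ell\in\mathcal Z$, then optimality of $h_0$ and (P1) give $J_\ell(t)=O(\ell^{3/2})$, uniformly in $t$. By continuity of translation in $L^1$, this applies to all $t\in\mathcal Z$ outside a set of measure $o(1)$. Thus $p|\mathcal Z|=0$, and $P(H=x)=E|\mathcal Z|=0$. ∎

## 7. Proofs of the statistical results

**Proof of Theorem 2.**

*Step 1: coordinates.* Use the Poisson model whose marks have the law of $-\varepsilon/\sigma$ under $P_0$. Choose $L$ and $r$ by
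$$\frac{L^2}{G(L)}=\sigma\sqrt{\frac{n\pi_0}{2f_1f_2}},\qquad r=\frac{\sigma}{\sqrt\lambda}.$$
Then $r^4=2\theta\sigma^2f_1f_2/(n\pi_0)$ and $\log L\sim\frac14\log n$. By (19), $r/r_n\to1$.

Define coordinates $(t,x)$ by
$$rx=f_1(\xi-\xi_0)_1+f_2(\xi-\xi_0)_2,\qquad rt/\theta=f_1(\xi-\xi_0)_1-f_2(\xi-\xi_0)_2.$$
The intensity $n\pi_0$ becomes $\lambda$. Boundaries of upper sets become $\theta^{-1}$-Lipschitz graphs.

Fix $v$, and put $c_n=f(\xi_0)+rv$. By the characterization of isotonic projections [RWD], the set $U=\{\hat f_n>c_n\}$ maximizes $\sum_{X_i\in U}(Y_i-c_n)$ over upper sets. Let $\gamma_n$ be its boundary. After an arbitrarily small change, $\gamma_n$ strictly separates the design points in $U$ from the others.

*Step 2: rough localization.* Let $T\asymp\log^4n$ be a power of two. We claim that $|\gamma_n(\pm T)|\le\log^3n$ with probability tending to one.

Let $\xi$ correspond to one of the points $(\pm T,-\log^3n)$. Put $\Delta=n^{-1/4}\log^2n$ and $\xi'=\xi+(\Delta,\Delta)$. By (B) and monotonicity, $f\le c_n-\Delta$ on $[0,\xi']$.

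Suppose $\xi\in U$. Then $V=U\cap[0,\xi']$ has area at least $\Delta^2$. Since $U\setminus V$ is an upper set, optimality gives $\sum_V(\varepsilon_i-\Delta)\ge0$.

Every upper subset of $[0,\xi']$ with area in $[w,2w]$ lies in
$$\{z\le\xi':(\xi'_1-z_1)(\xi'_2-z_2)\le2w\}.$$
Inside the square, this set is covered by $O(\log n)$ disjoint rectangles of area $O(w)$. For each fixed such subset, the sum of $\varepsilon_i-\Delta$ has mean at most $-cn\Delta w$. Apply Lemma 4 and Markov's inequality, and sum over $w=2^k\Delta^2$, $k\ge0$:
$$P(\xi\in U)\le\sum_w\frac{C\sqrt{nw}\,\log^{7/4}n}{n\Delta w}\le C\log^{-9/4}n.$$
The points $(\pm T,\log^3n)$ are handled symmetrically. This proves the claim.

On this event, $\gamma_n$ and all its competitors on $[-T,T]$ stay in a window of size $O(\log^5n)$. In the original coordinates, this window lies within $O(n^{-1/4}\log^5n)$ of $\xi_0$.

*Step 3: coupling.* Poissonize the sample size. Inside the window this changes a total absolute mark mass $O_P(\log^Cn)$, which is negligible after division by $\sqrt\lambda$.

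By (B), we can couple the resulting process with the homogeneous Poisson model, by thinning and by coupling marks. On the union of the two processes, let $\zeta$ be the sample mark $(c_n-Y)/\sigma$ minus the homogeneous mark. Absent marks count as zero. Then $\zeta$ has uniformly exponential tails, and its conditional absolute mean is at most $n^{-c}$ in the window.

By Lemma 4 and (2), the signed sums $\lambda^{-1/2}\sum\zeta$ under paths are uniformly within $o_P(1)$ of their means. Since $\sqrt\lambda/\sigma=1/r$, assumption (B) shows that these means are
$$\Big(\frac{\pi}{\pi_0}\,\frac{c_n-f}{r}\Big)[\gamma]=\int(v\gamma-\gamma^2/2)+o(1),$$
uniformly in the window.

Maximizing the sum of $Y_i-c_n$ above a path is the same as maximizing the sum of $c_n-Y_i$ below it. Hence $\gamma_n$ is within $o_P(1)$ of $\mathcal E_v$-optimal in the Poisson model, simultaneously on all subintervals of $[-T,T]$.

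*Step 4: conclusion.* By Theorem 9, Lemma 10 and Proposition 11, $\gamma_n(0)\Rightarrow H+v$. The point $\xi_0$ lies in $U$ if the boundary passes below it, and outside $U$ if the boundary passes above it. Since $H$ is symmetric and has no atoms,
$$P\big(\hat f_n(\xi_0)>f(\xi_0)+rv\big)\to P(H+v<0)=P(H>v).\qquad∎$$

**Proof of Corollary 3.** Apply Theorem 2 to the responses $1\{Y_i>y_n\}$. They satisfy (A) and (B) whenever $y_n=y_0+O(r_n)$. By symmetry of $H$,
$$\big(\hat F_{\xi_0}(y_n)-F_{\xi_0}(y_n)\big)/r_n\Rightarrow H.$$
Taking $y_n=y_0$ gives the first assertion.

For the second, take $y_n=y_0+vr_n/F'_{\xi_0}(y_0)$. Then $F_{\xi_0}(y_n)=\beta+vr_n+o(r_n)$, and
$$\{\hat F_{\xi_0}(y_n)>\beta\}\subset\{\hat Q\le y_n\}\subset\{\hat F_{\xi_0}(y_n)\ge\beta\}.$$
Both outer probabilities tend to $P(H>-v)=P(H\le v)$. ∎
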